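\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Unbounded Orbits for Piecewise Rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{\hfill $\square$ \medskip}

\def\H{\mathbb{H}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}

\begin{document}
\maketitle

\begin{abstract}
We prove that an invertible piecewise rotation of two half-planes has unbounded orbits whenever its angle is an irrational multiple of $\pi$. This settles the boundedness problem left open by Goetz and Quas [{\bf GQ}]. The same argument gives unbounded orbits for every piecewise linear Fermi--Ulam accelerator, and for outer billiards on almost every hyperbolic polygon.
\end{abstract}

\section{Introduction}

Cut the plane along a line, slide one half against the other, and rotate the result. Unless the angle is a multiple of $\pi$, this map is conjugate by a similarity to the {\it piecewise rotation}
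\begin{equation}
\label{rot}
T(z)=\begin{cases}
\lambda(z+\sigma+1) & \text{if } \operatorname{Im} z>0,\\
\lambda(z+\sigma-1) & \text{if } \operatorname{Im} z<0,
\end{cases}
\qquad \lambda=e^{2\pi i\theta}\neq \pm 1,\quad \sigma\in\R .
\end{equation}
These are the invertible members of a family introduced by Boshernitzan and Goetz [{\bf BG}], who showed that the non-invertible members are globally attracting or globally repelling. The invertible case is the borderline one. The map preserves area, and there is no net flux at infinity of the kind that decides boundedness in [{\bf AG}].

Goetz and Quas [{\bf GQ}] studied this case. For $\sigma=0$, their results say that all orbits are bounded when $\theta$ is rational, and that almost every orbit is recurrent when $\theta$ is irrational. Cheung, Goetz and Quas [{\bf CGQ}] then found, at each irrational $\theta$, periodic islands which fill about $85$ percent of the plane. Some particular rational angles are analyzed in [{\bf BK}]. These results leave open whether all orbits are bounded when $\theta$ is irrational. As far as we know, the answer was not known for a single irrational $\theta$. Our main result gives it for all of them.

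\begin{theorem}[Unbounded Orbits]
Let $\theta$ be irrational and let $\sigma\in\R$.
\begin{enumerate}
\item For almost every $x\in\R$, the backward orbit of $x$ and the forward orbits of the two points $\lambda(x+\sigma\pm1)$ are defined for all time and are unbounded.
\item Every open set which meets $\R$ contains a Cantor set of points whose orbits are defined for all time and are unbounded in both directions.
\end{enumerate}
\end{theorem}

So for $\sigma=0$ there is an unbounded orbit if and only if $\theta$ is irrational. Schwartz found the same dichotomy for outer billiards on kites [{\bf S1}], and he proved the irrational half of it for the plaid model in [{\bf S0}].

Our proof takes its tree construction from [{\bf S0}]. There, each grid line has a {\it capacity} which limits how often the orbits can cross it, and a line of capacity $2$ forces a big orbit. The obvious limit of the big orbits lands on the discontinuity set. Schwartz gets around this by arranging copies of them in a binary tree, and choosing a good limit from the resulting Cantor set of limits.

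We use a loosely analogous notion of capacity to force big orbits, and a binary tree of copies to move them off the discontinuities. The source of the capacity is different. In [{\bf S0}] it is arithmetic and is defined at rational parameters. Here it is geometric. We carry a small disk along each bounded orbit, and shrink the disk whenever the discontinuity line would cut it. Each point of the line accounts for at most two of these events. No Diophantine input is needed.

The principle that an unmatched discontinuity obstructs invariant sets is familiar in one dimension, from Kesten [{\bf Kes}], Oren [{\bf O}] and Keane [{\bf Kea}]. In those settings there are finitely many points of discontinuity. The capacity bound replaces this finiteness.

The argument applies to three other systems. The first is the Fermi--Ulam accelerator, in which a particle bounces elastically between a fixed wall at $0$ and a moving wall at $l(t)>0$. Ulam [{\bf U}] asked whether the particle can gain unlimited energy when the wall goes back and forth at constant speed. Zharnitsky [{\bf Z}] found such orbits for Ulam's parameters, where $\max l/\min l=2$. Dong and Zhou [{\bf DZ}] analyzed the resonant cases, where this ratio is an integer. We need no resonance.

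\begin{theorem}[Accelerator]
Let $l$ be positive, continuous, periodic, piecewise linear and not constant. For a residual set of initial conditions, the motion is defined for all time and the speed is unbounded in both the past and the future. If the slopes of $l$ are commensurable, as in Ulam's model, this also holds for almost every initial condition.
\end{theorem}

The second system is polygonal outer billiards in the hyperbolic plane. Dogru and Tabachnikov [{\bf DT}] showed that all orbits escape for a class of large polygons, and that all orbits are periodic for the regular right-angled polygons. The next result has no size restriction.

\begin{theorem}[Hyperbolic]
Let $n\geq3$. Outer billiards on almost every convex $n$-gon in $\H^2$ has uncountably many orbits which are unbounded in both directions.
\end{theorem}

The third system is the sawtooth standard map of the torus $\R^2/\Z^2$,
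\begin{equation}
\label{saw}
T(x,p)=(x+p',p'),\qquad p'=p-k(x-1/2),\qquad 0<x<1,
\end{equation}
where $k=2-2\cos 2\pi\theta$. Its {\it exceptional set} $E$ is the closure of the set of points whose forward or backward orbit meets a discontinuity. Ashwin [{\bf A}] gave numerical evidence that $E$ has positive area.

\begin{theorem}[Sawtooth]
If $\theta$ and $k$ are both irrational, then the sawtooth map has a forward orbit which is dense in $E$.
\end{theorem}

We do not show that any of our orbits tend to infinity, or that the unbounded orbits of a piecewise rotation have positive area. The method also says nothing about polygonal outer billiards in the Euclidean plane, where the connections defined in \S \ref{defs} do occur.

The paper is laid out as follows.
\begin{itemize}
\item In \S 2 we set up a class of piecewise isometries and state the Exit Lemma, our main tool.
\item In \S 3 we deduce the Unbounded Orbits Theorem from the Exit Lemma.
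\item In \S 4 we prove the Capacity Lemma, and from it the Exit Lemma.
\item In \S 5 we prove the Hyperbolic Theorem and the Sawtooth Theorem.
\item In \S 6 we adapt the argument to shears and prove the Accelerator Theorem.
\end{itemize}
The proofs use none of the results quoted above.

\section{Piecewise Isometries}

\subsection{Basic Definitions}
\label{defs}

\noindent{\bf The Maps:}
Let $M$ be the Euclidean plane, the hyperbolic plane, or a flat torus. A {\it line} is a complete geodesic, which in the torus we require to be closed. Segments always have positive length. Let each of $\Sigma$ and $\Sigma'$ be a finite union of lines, closed rays, and closed segments of lines. We consider a bijective local isometry
$$T: M-\Sigma\to M-\Sigma'.$$
The inverse of $T$ is a map of the same kind. On a line, {\it null} and {\it almost every} refer to length, which we denote by $|\cdot|$.

\medskip\noindent{\bf Orbits:}
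The forward orbit of $z$ is the sequence $z,Tz,T^2z,\dots$. It stops if it lands on $\Sigma$, and otherwise we call it {\it infinite}. Likewise the backward orbit stops if it lands on $\Sigma'$. A point is {\it singular} if one of its two orbits stops.

A {\it singular segment} is a segment $J$ such that, for some $n\ge0$, either $T^n$ is defined on $J$ and $T^nJ\subset\Sigma$, or $T^{-n}$ is defined on $J$ and $T^{-n}J\subset\Sigma'$. The domain of $T^{\pm n}$ is a countable union of open disks, on each of which $T^{\pm n}$ is an isometry. Hence the set of singular points is a countable union of singular segments.

\medskip\noindent{\bf Connections:}
A {\it connection} is a segment of $\Sigma'$ which some $T^n$, with $n\geq0$, maps into $\Sigma$. A segment which contains no segment of $\Sigma$ meets $\Sigma$ in a finite set. So if there are no connections, only countably many points of $\Sigma'$ have a forward orbit which stops. The same goes for backward orbits of points of $\Sigma$.

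\medskip\noindent{\bf Seams:}
Let $I\subset\Sigma$ and $I'\subset\Sigma'$ be open segments, open rays, or lines. An isometry $\phi:I\to I'$ is a {\it seam} if $T$ is defined near $I$ on one side and has boundary values $\phi$ from that side. In this case $\phi^{-1}$ is a seam for $T^{-1}$.

\medskip\noindent{\bf Broken Orbits:}
Given a seam $\phi$ and a point $x\in I$, the sequence
$$\dots,\ T^{-2}x,\ T^{-1}x,\ x,\ \phi(x),\ T\phi(x),\ T^2\phi(x),\ \dots$$
is a {\it broken orbit}, provided that all its terms are defined. We call it {\it wide} if it is unbounded in both directions.

\subsection{The Exit Lemma}

Let $B\subset M$ be compact. Let $U_+$ be the set of points whose forward orbit has a term outside $B$. Define $U_-$ in the same way using backward orbits. Both sets are open and contain $M-B$.

\begin{lemma}[Exit]
Let $\phi:I\to I'$ be a seam. For almost every $x\in I\cap U_-$, the forward orbit of $\phi(x)$ either leaves $B$ or stops.
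\end{lemma}

Conservation of area implies that almost every orbit which enters $B$ leaves again. The Exit Lemma gives a conclusion of this kind on the discontinuity set, which area does not see. We prove it in \S 4.

\begin{lemma}[Slip]
Suppose that $T$ has no connections, and that $\phi,\psi:L\to L'$ are seams between lines. Then, up to null sets,
$$\phi(L\cap U_-)=L'\cap U_+=\psi(L\cap U_-).$$
In particular $L\cap U_-$ is invariant, up to a null set, under $\psi^{-1}\phi$.
\end{lemma}

\startproof
Since there are no connections, the Exit Lemma shows that $\phi(L\cap U_-)\subset U_+$ up to a null set. Applied to $T^{-1}$, it shows that $\phi^{-1}(L'\cap U_+)\subset U_-$ up to a null set. The same holds for $\psi$.
\endproof

We call $\psi^{-1}\phi$ the {\it slip} along $L$.

\section{The Main Argument}

\subsection{Orbits on the Line}
\label{online}

Let $T$ be as in Equation \ref{rot}, with $\theta$ irrational. Here $\Sigma=\R$ and $\Sigma'=\lambda\R$. The map $T^n$ carries a segment of $\Sigma'$ to a segment with direction $\lambda^{n+1}$, and this number is never real. Hence there are no connections. The two seams are
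$$\phi(x)=\lambda(x+\sigma+1),\qquad \psi(x)=\lambda(x+\sigma-1),$$
so the slip is $x\mapsto x+2$.

Let $B$ be the closed disk of radius $R$ about $0$. The set $\R\cap U_-$ contains every $x$ with $|x|>R$. By the Slip Lemma it is invariant, up to a null set, under translation by $2$. Hence it has full measure in $\R$. By the Slip Lemma again, $\Sigma'\cap U_+$ has full measure in $\Sigma'$. We now intersect over $R=1,2,3,\dots$ and discard the countably many orbits which stop. This proves Statement 1 of the Unbounded Orbits Theorem.

\subsection{Orbit Copying}

The orbits just found are all singular. The next lemma says that nearby points copy long pieces of them. For the rest of this section, $M$ is the Euclidean or the hyperbolic plane and $T$ is any map as in \S \ref{defs}.

\begin{lemma}[Copy]
Let $J$ be a singular segment. The following holds for all but finitely many $z\in J$. Suppose that $z=z_0$ is a term of a broken orbit $\{z_k\}$. Let $H_\epsilon$ be the open half-disk of radius $\epsilon$ centered at $z$, on a suitable side of $J$. Then for each $k\in\Z$, and all $\epsilon$ small enough depending on $k$, the map $T^k$ is defined on $H_\epsilon$ and agrees there with an isometry taking $z$ to $z_k$.
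\end{lemma}

\startproof
We treat the case $T^nJ\subset\Sigma$. The other case follows by inverting $T$. Exclude the endpoints of $J$, and the points which $T^n$ sends to a corner or crossing of $\Sigma$. A broken orbit has just one term in $\Sigma$, so the break occurs at $x=T^nz$. Near $x$, the segment $T^nJ$ coincides with the domain of the seam. Take the side of $J$ which $T^n$ carries to the side used by the seam. The step at the break is given by an isometry on a half-disk at $x$ on this side. Every other step is given by an isometry on a full disk.
\endproof

\subsection{A Tree of Limits}

\begin{lemma}[Tree]
Let $O\subset M$ be an open set which contains a singular point. Suppose that almost every point of every singular segment in $O$ lies on a wide broken orbit. Then $O$ contains a Cantor set of nonsingular points whose orbits are unbounded in both directions.
\end{lemma}

\startproof
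Suppose first that some half-disk $H_\epsilon\subset O$, attached to a wide broken orbit as in the Copy Lemma, contains no singular point. Since $H_\epsilon$ is connected, each $T^k$ agrees on all of $H_\epsilon$ with a single isometry, and this isometry takes $z$ to $z_k$. So the orbit of each point of $H_\epsilon$ stays within $\epsilon$ of the broken orbit for all time, and we are done. From now on we assume that every such half-disk contains a singular point.

Let $\ell_1,\ell_2,\dots$ be lines whose union contains all the singular points. Let $B_m$ be the closed disk of radius $m$ about a fixed point. Call a closed disk in $O$ {\it marked} if its interior contains a singular point. We claim that, for each $m$, any marked disk $\Delta$ contains two disjoint marked disks such that
\begin{itemize}
\item both have radius less than $2^{-m}$ and miss $\ell_m$;
\item the forward and backward orbits of all their points leave $B_m$.
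\end{itemize}

To see this, take a singular segment $J$ in the interior of $\Delta$. Choose $z\in J$ which lies on a wide broken orbit and to which the Copy Lemma applies. If $J\not\subset\ell_m$, choose $z\notin\ell_m$. In either case, for small $\epsilon$, the half-disk $H_\epsilon$ lies in $\Delta$ and misses $\ell_m$. There are indices $k<0<k'$ with $z_k,z_{k'}\notin B_m$. By the Copy Lemma, for small $\epsilon$, both $T^kH_\epsilon$ and $T^{k'}H_\epsilon$ are defined and miss $B_m$. By assumption $H_\epsilon$ contains a singular point, and hence a singular segment. Two small disks centered at distinct points of this segment satisfy the claim.

Start with one marked disk and apply the claim repeatedly, with $m=1,2,3,\dots$. This gives a binary tree of nested disks. Each infinite branch shrinks to a point, and these points form a Cantor set. Such a point lies on no $\ell_m$, so it is nonsingular. Its orbit leaves every $B_m$ in both directions.
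\endproof

For the map in Equation \ref{rot}, Statement 1 says that almost every point of $\Sigma$ and of $\Sigma'$ lies on a wide broken orbit. The same is then true on every singular segment. So the Tree Lemma gives Statement 2. Only the Exit Lemma remains to be proved.

\section{The Capacity Lemma and the Exit Lemma}

\subsection{Free Disks}
\label{free}

We return to the setting of \S 2 and fix the compact set $B$. Call a point $y\in\Sigma'$ {\it trapped} if its forward orbit is infinite and stays in $B$. Define
$$K=\{T^ny:\ y \text{ is trapped},\ n\geq0\}\subset B.$$
We call a set {\it free} if it is disjoint from $K$.

\begin{lemma}
\label{basic}
The set $K$ has the following properties.
\begin{enumerate}
\item A point $T^ny\in K$ determines the pair $(y,n)$.
\item $U_-$ is free.
\item If $D\subset M-\Sigma$ is free then $T(D)$ is free.
\end{enumerate}
\end{lemma}

\startproof
The backward orbit of $T^ny$ stays in $B$ and stops at $y$ after exactly $n$ steps. This gives the first two statements. For the third, suppose that $Tw=T^ny\in K$ with $w\in D$. The image of $T$ misses $\Sigma'$, so $n\geq1$. Then $w=T^{n-1}y\in K$, a contradiction.
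\endproof

Let $x\in I\cap U_-$. Since $U_-$ is open, a small half-disk at $x$ is free. Its image under $T$ is a free half-disk at $\phi(x)$. Hence there is a free open disk tangent to $I'$ at $\phi(x)$.

Fix a segment $J\subset I'$, a side of $J$, and a radius $r_0>0$. When $M$ is a torus, take $r_0$ so small that every disk of radius $4r_0$ is embedded and meets each line of the family $\mathcal L$ below in at most one chord. Let $Z$ be the set of trapped points $y\in J$ such that the open disk of radius $r_0$, tangent to $J$ at $y$ on the chosen side, is free. Countably many such sets $Z$ cover all the points $\phi(x)$ which violate the Exit Lemma. So it suffices to prove that
\begin{equation}
\label{goal}
|Z|=0.
\end{equation}
Being trapped is a Borel condition on $y$, and freeness of the open disk is a closed condition. Hence $Z$ is a Borel set, as are the subsets defined below.

\subsection{Shrinking the Disks}

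Let $\mathcal L$ be a finite family of lines whose union $\widehat\Sigma$ contains $\Sigma$. For $y\in Z$, the map $T^n$ is an isometry near $y$. It carries a short piece of $J$ to a segment $J_n(y)$ through $T^ny$, with a chosen side.

We remove from $Z$ those $y$ for which some $J_n(y)$ crosses a line of $\mathcal L$ transversely at $T^ny$. For each $n$ such points are isolated, so we have removed a countable set. (For a piecewise rotation $\widehat\Sigma=\Sigma$, and nothing is removed.)

Let $D_n(y,r)$ be the open disk of radius $r$ tangent to $J_n(y)$ at $T^ny$, on the chosen side. These disks are nested. More precisely,
\begin{equation}
\label{nest}
\overline{D_n(y,r)}-\{T^ny\}\subset D_n(y,r')\qquad\text{when } r<r'\le r_0.
\end{equation}
Starting with $r_0(y)=r_0$, define
$$r_{n+1}(y)=\max\{r\leq r_n(y):\ D_n(y,r)\cap\widehat\Sigma=\emptyset\}.$$
This number is positive, because any line of $\mathcal L$ through $T^ny$ is tangent to all the disks $D_n(y,r)$. We usually write $r_n$ for $r_n(y)$.

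The disk $D_n(y,r_{n+1})$ and its boundary point $T^ny$ both miss $\Sigma$. So $T$ maps this disk isometrically onto $D_{n+1}(y,r_{n+1})$. By Statement 3 of Lemma \ref{basic} and induction, every disk $D_n(y,r_n)$ is free. Together with Equation \ref{nest}, this gives
\begin{equation}
\label{one}
\overline{D_n(y,r)}\cap K=\{T^ny\}\qquad\text{when } 0<r<r_n(y).
\end{equation}

We call $(y,n)$ a {\it cut} if $r_{n+1}(y)<r_n(y)$. In this case some line $L\in\mathcal L$ meets $D_n(y,r)$ for every $r\in(r_{n+1},r_n]$. If there are several such lines, take the first in a fixed order. The line $L$ does not contain $T^ny$, and it is tangent to the disk $D_n(y,r_{n+1})$. We call this disk the {\it cut disk}. We call its point of tangency with $L$ the {\it contact point}, and we say that the cut occurs on $L$.

\subsection{The Capacity of a Line}

\begin{lemma}[Capacity]
Each point of a line $L\in\mathcal L$ is the contact point of at most two cuts on $L$, one from each side.
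\end{lemma}

\startproof
Suppose that the cuts $(y,n)$ and $(y',n')$ have cut disks $D$ and $D'$ which are tangent to $L$ at the same point and on the same side. One of the disks contains the other, say $D\subset D'$. Then $T^ny$ lies in $\overline{D'}\cap K$. By Equation \ref{one}, we have $T^ny=T^{n'}y'$. By Statement 1 of Lemma \ref{basic}, the two cuts are the same.
\endproof

\begin{lemma}
\label{finite}
Almost every $y\in Z$ has only finitely many cuts.
\end{lemma}

\startproof
When $M$ is a torus, we lift the following construction to the plane. Consider a cut $(y,n)$ on $L$, with contact point $c$. The cut disk is tangent at $T^ny$ to the line containing $J_n(y)$, and at $c$ to $L$. Reflection in a suitable diameter of the disk interchanges $T^ny$ and $c$, and therefore interchanges these two lines. So $c$ is obtained from $y$ by applying $T^n$ and then this reflection.

As the cut varies, only countably many isometries occur as local forms of $T^n$. Hence only countably many pairs of lines occur. At most two reflections interchange a given pair of distinct lines. So the cuts fall into countably many classes such that, on each class, $n$ and $L$ are constant and the map $y\mapsto c$ is the restriction of an isometry.

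Let $Z_n$ be the set of $y\in Z$ such that $(y,n)$ is a cut. Every contact point is within $2r_0$ of $B$. Let $\Lambda$ be the length of the part of $\widehat\Sigma$ within $2r_0$ of $B$. Summing over the classes and using the Capacity Lemma, we get
$$\sum_{n=0}^\infty|Z_n|\leq2\Lambda<\infty.$$
By the Borel--Cantelli Lemma, almost every $y$ lies in finitely many $Z_n$.
\endproof

\subsection{The End of the Proof}
\label{end}

Given $\rho>0$, let $Z(\rho)$ be the set of $y\in Z$ with $r_n(y)>\rho$ for all $n$. By Lemma \ref{finite}, almost every point of $Z$ lies in one of the sets $Z(1/m)$. So Equation \ref{goal} follows once we know that each $Z(\rho)$ is null.

Let $Q$ be the set of centers of the disks $D_0(y,r)$, with $y\in Z(\rho)$ and $0<r<\rho$. The map $T^n$ takes the center of $D_0(y,r)$ to the center of $D_n(y,r)$. By Equation \ref{one}, the unique point of $K$ nearest to the latter center is $T^ny$, and this point determines $n$. Hence the sets $Q,TQ,T^2Q,\dots$ are pairwise disjoint. They have equal area and lie in a bounded set, so $Q$ has area $0$. By Fubini's Theorem, $Z(\rho)$ is null.

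This proves the Exit Lemma, and with it the Unbounded Orbits Theorem.

\section{Two More Piecewise Isometries}

\subsection{Hyperbolic Outer Billiards}

Let $P\subset\H^2$ be a compact convex polygon with vertices $v_1,\dots,v_n$, indexed cyclically. Let $h_j$ be the half-turn about $v_j$. Let $L_j$ be the line through $v_j$ and $v_{j+1}$. Then $L_j-P$ consists of two open rays: $A_j$, which starts at $v_j$, and $A_j'$, which starts at $v_{j+1}$.

The rays $A_j$ divide the exterior of $P$ into open wedges $W_j$, where $W_j$ has apex $v_j$ and sides on $L_{j-1}$ and $L_j$. The outer billiards map is given by $T=h_j$ on $W_j$. The image wedges $h_j(W_j)$ are those into which the rays $A_j'$ divide the exterior. We let $T$ be the identity inside $P$. This puts us in the setting of \S \ref{defs}, with
$$\Sigma=\partial P\cup A_1\cup\dots\cup A_n,\qquad
\Sigma'=\partial P\cup A'_1\cup\dots\cup A'_n.$$
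An orbit which starts outside $P$ stays outside $P$.

A word in the $h_j$ is {\it reduced} if consecutive letters differ. We call $P$ {\it generic} if no nonempty reduced word is the identity.

\begin{lemma}
Almost every convex $n$-gon is generic.
\end{lemma}

\startproof
A given nonempty reduced word is the identity on a real analytic subset of $(\H^2)^n$. It suffices to show that this subset is proper, and for this we use the classical ping-pong argument. Place each $v_j$ on the boundary of a closed half-plane $Y_j$, with the $Y_j$ pairwise disjoint. Then $h_j$ maps the complement of $Y_j$ into $Y_j$. So the word moves a point outside all the $Y_j$ into one of them.
\endproof

\begin{lemma}
\label{nocon}
If $P$ is generic, then no connection lies outside $P$.
\end{lemma}

\startproof
Suppose that $T^m$ maps a segment of $A_i'$ into $A_j$. These rays share no segment, so $m\geq1$. On the segment, $T^m$ is given by a word $w=h_{i_m}\cdots h_{i_1}$, and $w(L_i)=L_j$. This word is reduced because each $W_a$ is disjoint from $h_a(W_a)$. Also $i_1\notin\{i,i+1\}$, because $W_i$ and $W_{i+1}$ miss $L_i$. Hence
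$$g=w\,h_ih_{i+1}\,w^{-1}$$
is a reduced word which begins and ends with the letter $h_{i_m}$. As an isometry, $g$ is a translation along $L_j$. Choose $h\in\{h_j,h_{j+1}\}$ different from $h_{i_m}$. Since $h$ is a half-turn about a point of $L_j$, the product $hghg$ is the identity. But it is a nonempty reduced word.
\endproof

\noindent{\bf Proof of the Hyperbolic Theorem:}
Let $P$ be generic and let $B$ be compact. By Lemma \ref{nocon}, only countably many forward orbits from $A_j'$, and backward orbits from $A_j$, stop. Identify $L_j$ isometrically with $\R$ so that $v_j=0$ and $v_{j+1}=e>0$. Then $A_j=(-\infty,0)$ and $A_j'=(e,\infty)$. We have the two seams
$$h_j(s)=-s\quad (s<-e),\qquad\qquad h_{j+1}(s)=2e-s\quad (s<0).$$
Apply the Exit Lemma to the first seam, and then to the inverse of the second. For almost every $s<-2e$ we get
$$s\in U_-\quad\Longrightarrow\quad -s\in U_+\quad\Longrightarrow\quad s+2e\in U_-.$$
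All sufficiently negative $s$ lie in $U_-$. Hence $U_-$ has full measure in $A_j$. Using the first seam again, we see that $U_+$ has full measure in $A_j'$.

Now let $B$ exhaust $\H^2$. Almost every point of $A_j$ lies on a wide broken orbit through the second seam, and almost every point of $A_j'$ lies on one through the first. So the Tree Lemma applies with $O=\H^2-P$.
\endproof

\subsection{The Sawtooth Map}

Let $T$ be as in Equation \ref{saw}. Its linear part has determinant $1$ and trace $2\cos2\pi\theta$. In a suitable flat metric on the torus, this linear part is a rotation by $\pm2\pi\theta$. Here $\Sigma=\{x=0\}$ and $\Sigma'=\{x=p\}$. Since $\theta$ is irrational, there are no connections, just as in \S \ref{online}. The two seams are
$$(0,p)\mapsto(p\pm k/2,\ p\pm k/2).$$
So the slip is the rotation $p\mapsto p+k$ of the circle $\Sigma$, and this is ergodic.

\medskip\noindent{\bf Proof of the Sawtooth Theorem:}
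Let $O$ be an open set which meets $E$, and let $B$ be its complement. Then $U_+$ and $U_-$ consist of the points whose forward and backward orbits, respectively, visit $O$. Since $O$ contains a singular point, one of the relatively open sets $\Sigma\cap U_-$ and $\Sigma'\cap U_+$ is nonempty. By the Slip Lemma and ergodicity, both have full measure. Let $O$ run through the members of a countable basis which meet $E$. We find that the forward orbit of almost every point of $\Sigma'$ is infinite and dense in $E$.
\endproof

\section{The Fermi--Ulam Accelerator}

\subsection{Unfolding}

Let $\dots<t_0<t_1<\cdots$ be the times at which the slope of $l$ changes, with $N$ of them in each period. Let $l_j=l(t_j)$ and $\tau_j=t_{j+1}-t_j$. Let $u_j$ be the slope of $l$ on $(t_j,t_{j+1})$. Thus $u_j\neq u_{j-1}$. The motion is undefined when the particle hits the moving wall at one of the times $t_j$.

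We unfold the motion in the usual way. The states $(x,v)$ and $(-x,-v)$ represent the same position and velocity, and the particle passes through the fixed wall. At the moving wall the velocity $v$ becomes $2u_j-v$, which we record as a jump from $(l,v)$ to $(-l,v-2u_j)$. So between $t_j$ and $t_{j+1}$ the particle moves freely, and its state is read modulo the vector $(2l(t),2u_j)$.

The states just before time $t_j$ therefore form the cylinder
$$C_j=\R^2/\Z(2l_j,2u_{j-1}).$$
Let $M$ be the disjoint union of these cylinders, with indices mod $N$. Let $\Sigma_j\subset C_j$ be the line of points $\alpha_j(v)=(l_j,v)$. A point of $C_j-\Sigma_j$ has a unique representative with $|x|<l_j$, and $|v|$ is then the speed. For this representative,
\begin{equation}
\label{shear}
T(x,v)=(x+\tau_jv,\ v)\in C_{j+1}.
\end{equation}
The strip $|x|<l_j$ is an open fundamental domain for translation by $(2l_j,2u_j)$, and the shear takes this vector to $(2l_{j+1},2u_j)$. Hence $T$ is a bijection from $C_j-\Sigma_j$ to $C_{j+1}-\Sigma_j'$, where $\Sigma_j'$ is the line of points $\beta_j(v)=(l_j+\tau_jv,v)$. Put $\Sigma=\bigcup\Sigma_j$ and $\Sigma'=\bigcup\Sigma'_j$. An orbit has unbounded speed exactly when it leaves every compact subset of $M$.

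The map $T$ preserves area, horizontal vectors, and the form $dv$. We measure length along $\Sigma$ and $\Sigma'$ by $|dv|$, and we keep the terminology of \S 2. The two seams along $\Sigma_j$ are
$$\alpha_j(v)\mapsto\beta_j(v),\qquad\qquad
\alpha_j(v)\mapsto\beta_j(v+2u_j-2u_{j-1}).$$
The second formula comes from the representative $(-l_j,v-2u_{j-1})$ of $\alpha_j(v)$. So the slip along each $\Sigma_j$ is a nonzero translation. There are no connections, because $\Sigma$ is vertical, while $dx/dv>0$ along $\Sigma'$ and along all its forward images.

\subsection{The Exit Lemma for Shears}

\begin{lemma}
The Exit Lemma holds for $T$ and for $T^{-1}$.
\end{lemma}

\startproof
We repeat \S 4 with horizontal intervals in place of disks. Define $K$ as before. Lemma \ref{basic} is unchanged. As in \S \ref{free}, it suffices to show that $|Z|=0$, where now $Z$ is the set of trapped points of a segment $J\subset\Sigma'$ which have a free open horizontal interval of small length $r_0$ on a given side. Say that this is the right side.

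Let $D_n(y,r)$ be the open horizontal interval of length $r$ with left endpoint $T^ny$. Let $r_{n+1}$ be the largest $r\le r_n$ such that $D_n(y,r)$ misses $\Sigma$. This is positive since $T^ny\notin\Sigma$. The map $T$ takes $D_n(y,r_{n+1})$ onto $D_{n+1}(y,r_{n+1})$. So every $D_n(y,r_n)$ is free.

At a cut, the right endpoint $c$ of $D_n(y,r_{n+1})$ lies on $\Sigma$. The point $c$ determines the cut, because $T^ny$ is the first point of $K$ to the left of $c$. This is the Capacity Lemma. The cuts fall into countably many classes, on each of which $y\mapsto c$ is a translation in the coordinate $v$. Hence $\sum|Z_n|$ is at most the length of the part of $\Sigma$ within $r_0$ of $B$. So almost every $y\in Z$ has finitely many cuts.

Finally, define $Z(\rho)$ as in \S \ref{end}, and let $Q$ be the union of the intervals $D_0(y,\rho)$ over $y\in Z(\rho)$. The first point of $K$ to the left of a point of $D_n(y,\rho)$ is $T^ny$. So the sets $T^nQ$ are pairwise disjoint, and they lie in a compact set. Hence $Q$ has area $0$ and $Z(\rho)$ is null.

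We have used only that $T$ is a bijection, that it is locally a horizontal shear followed by a translation, and that $\Sigma$ and $\Sigma'$ are transverse to the horizontal. These properties also hold for $T^{-1}$.
\endproof

The Slip Lemma now applies to each $\Sigma_j$. As in \S \ref{online}, we conclude that almost every point of $\Sigma$ has an infinite unbounded backward orbit, and that almost every point of $\Sigma'$ has an infinite unbounded forward orbit.

\subsection{Proof of the Accelerator Theorem}

\noindent{\bf Arbitrary Slopes:}
Let $O\subset M$ be open and nonempty. Take a vertical segment in $O$. If its iterates never met $\Sigma$, they would be segments whose horizontal extent tends to infinity, by Equation \ref{shear}. But a segment in $C_j-\Sigma_j$ has horizontal extent at most $2l_j$. Hence $O$ contains a singular point, and so a singular segment.

Almost every point of this segment lies on a wide broken orbit. The Copy Lemma holds with affine maps in place of isometries, by the same proof. So $O$ meets $U_+\cap U_-$ for every compact $B$. In other words, $U_+\cap U_-$ is open and dense. Let $B$ run through a countable exhaustion of $M$. The singular points form a countable union of segments. Hence the nonsingular points which are unbounded in both directions form a residual set.

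\medskip\noindent{\bf Commensurable Slopes:}
Suppose that all the $u_j$ lie in $u\Z$, with $u>0$. Then $v$ mod $2u$ is well defined on $M$ and is invariant under $T$. Let $M_a$ be the closed set where it equals $a$.

Along a periodic orbit with initial velocity $v$, the total change in $x$ has the form $tv+\gamma$. Here $t>0$ is a multiple of the period of $l$, and $\gamma$ lies in the group generated by the numbers $2l_j$ and $2\tau_ju$. This change is $0$, so only countably many $v$ can occur. Hence, for almost every $a$,
\begin{itemize}
\item $M_a$ contains no periodic point;
\item every point of $\Sigma'\cap M_a$ has an infinite unbounded forward orbit.
\end{itemize}
Fix such an $a$. Suppose that some $z\in M_a$ has an infinite forward orbit which lies in a compact set $B$.

At a point $c\in\Sigma\cap M_a$, both seams take values in $\Sigma'\cap M_a$. So every point of $M-\Sigma$ near $c$ has a forward orbit which leaves $B$. The orbit of $z$ therefore does not accumulate on $\Sigma$, and it keeps some horizontal distance $\rho>0$ from $\Sigma$. Thus, for every point $w$ of this orbit and every $q\ge0$,
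\begin{equation}
\label{rigid}
T^q(w+(\delta,0))=T^qw+(\delta,0)\qquad\text{when }|\delta|<\rho.
\end{equation}

The set $M_a\cap B$ lies in finitely many horizontal segments. By the pigeonhole principle, some point $w$ of the orbit satisfies $T^qw=w+(\delta,0)$ with $q\geq1$ and $|\delta|<\rho$. We have $\delta\neq0$ because $w$ is not periodic. By Equation \ref{rigid} and induction, $T^{mq}w=w+(m\delta,0)$ for all $m\geq0$. Every horizontal ray meets $\Sigma$, so one of these points is at horizontal distance less than $\rho$ from $\Sigma$. This is a contradiction.

So, for almost every $a$, every infinite forward orbit in $M_a$ is unbounded. The same argument applies to backward orbits. The singular points have area $0$, and Fubini's Theorem finishes the proof.
\endproof

\section{References}

{\parindent=0pt \parskip=8pt

[{\bf A}] P. Ashwin, {\it Elliptic behaviour in the sawtooth standard map}, Phys. Lett. A {\bf 232} (1997) 409--416.

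[{\bf AG}] P. Ashwin and A. Goetz, {\it Cone exchange transformations and boundedness of orbits}, Ergodic Theory Dynam. Systems {\bf 30} (2010) 1311--1330.

[{\bf BG}] M. Boshernitzan and A. Goetz, {\it A dichotomy for a two-parameter piecewise rotation}, Ergodic Theory Dynam. Systems {\bf 23} (2003) 759--770.

[{\bf BK}] N. B\'edaride and I. Kabor\'e, {\it Symbolic dynamics of a piecewise rotation: case of the non symmetric bijective maps}, arXiv:1705.05009 (2017).

[{\bf CGQ}] Y. Cheung, A. Goetz and A. Quas, {\it Piecewise isometries, uniform distribution and $3\log2-\pi^2/8$}, Ergodic Theory Dynam. Systems {\bf 32} (2012) 1862--1888.

[{\bf DT}] F. Dogru and S. Tabachnikov, {\it On polygonal dual billiard in the hyperbolic plane}, Regul. Chaotic Dyn. {\bf 8} (2003) 67--82.

[{\bf DZ}] C. Dong and J. Zhou, {\it On the original Ulam's problem and its quantization}, arXiv:2506.01684 (2025).

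[{\bf GQ}] A. Goetz and A. Quas, {\it Global properties of a family of piecewise isometries}, Ergodic Theory Dynam. Systems {\bf 29} (2009) 545--568.

[{\bf Kea}] M. Keane, {\it Interval exchange transformations}, Math. Z. {\bf 141} (1975) 25--31.

[{\bf Kes}] H. Kesten, {\it On a conjecture of Erd\H{o}s and Sz\"usz related to uniform distribution mod $1$}, Acta Arith. {\bf 12} (1966) 193--212.

[{\bf O}] I. Oren, {\it Admissible functions with multiple discontinuities}, Israel J. Math. {\bf 42} (1982) 353--360.

[{\bf S0}] R. E. Schwartz, {\it Unbounded Orbits in the Plaid Model}, arXiv:1507.03284 (2015).

[{\bf S1}] R. E. Schwartz, {\it Outer Billiards on Kites}, Annals of Math. Studies {\bf 171} (2009).

[{\bf U}] S. Ulam, {\it On some statistical properties of dynamical systems}, Proc. Fourth Berkeley Symposium on Mathematical Statistics and Probability, Vol. III (1961) 315--320.

[{\bf Z}] V. Zharnitsky, {\it Instability in Fermi--Ulam ping-pong problem}, Nonlinearity {\bf 11} (1998) 1481--1487.

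}

\end{document}
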